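\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{cite}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Two-phase Darcy flows and the Muskat problem]{Global stability and finite-time reduction to the Muskat problem for two-phase Darcy flows with general mobilities}
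\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the horizontally periodic, gravity driven motion of two fluids with arbitrary viscosities in a porous medium of dimension $d\geq2$. Initially the fluids may be mixed in any measurable way within a layer of half-width $H\geq1$, and the relative permeabilities are any smooth functions that vanish only to first order at the pure phases. We prove that every vanishing diffusion limit and every entropy solution of the governing Buckley--Leverett--Darcy system separates completely by the time $CH$. From then on it coincides with a real-analytic solution to the classical Muskat problem, which satisfies the Rayleigh--Taylor condition and converges to a flat interface at the exponential rate of the linearized problem. In particular, for all viscosities and in all dimensions, a Rayleigh--Taylor stable classical solution to the Muskat problem that survives beyond this time is global, no matter how large its slope has been.
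\end{abstract}

\maketitle

\section{Introduction and the main results}\label{S1}

Let $d\geq2$, $\T:=(\R/2\pi\mathbb Z)^{d-1}$, and $\Omega:=\T\times\R$. Points of $\Omega$ are written as $z=(x,y)$, and $n:=(0,\ldots,0,1)$. We consider the system
\begin{equation}\label{P}
\left\{\begin{aligned}
&\p_t\rho+\dv\big(\varphi(\rho)u-\Gamma(\rho)n\big)=\nu\Delta\rho,\\
&u=-\Lambda(\rho)\big(\nabla p+\varphi(\rho)n\big),\qquad \dv u=0,
\end{aligned}\right.
\end{equation}
which governs two incompressible fluids in a homogeneous porous medium. Here $\rho\in[0,1]$ is the saturation of the heavier fluid, $u$ is the total velocity, and $\nu\geq0$ is a small capillary diffusivity. The product of permeability, gravity, and density jump is scaled to $1$. The coefficients are
\[
\Lambda:=\lambda_-+\lambda_+,\qquad \varphi:=\lambda_-/\Lambda,\qquad \Gamma:=\lambda_-\lambda_+/\Lambda,
\]
where the mobilities $\lambda_\pm\in {\rm C}^\infty([0,1])$ of the heavy ($-$) and the light ($+$) fluid satisfy, for some $c_0>0$,
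\begin{equation}\label{MOB}
\lambda_-(0)=\lambda_+(1)=0,\qquad \lambda_-(\rho)\geq c_0\rho,\qquad\lambda_+(\rho)\geq c_0(1-\rho).
\end{equation}
The viscosities of the pure fluids are $\mu_-:=1/\lambda_-(1)$ and $\mu_+:=1/\lambda_+(0)$, and we put
\[
\beta:=\mu_--\mu_+,\qquad c_*:=1/(\mu_-+\mu_+).
\]

For $\nu=0$, \eqref{P} is the Buckley--Leverett equation \cite{BL42} coupled to Darcy's law. If moreover $\rho=\one_{[y<f(t,x)]}$, it reduces to the Muskat problem \cite{Mu34}
\begin{equation}\label{MP}
\left\{\begin{aligned}
&\mu_\pm u=-\nabla p-\one_{[y<f]}n\quad\text{in $[\pm(y-f)>0]$},\qquad \dv u=0\quad\text{in $\Omega$},\\
&\p_tf=u\cdot(-\nabla f,1)\quad\text{on $[y=f]$},
\end{aligned}\right.
\end{equation}
with $p$ continuous and $u(t)\in L_2(\Omega)$. The Rayleigh--Taylor condition for \eqref{MP} is
\begin{equation}\label{RT}
1+\beta\,\p_tf\geq0.
\end{equation}
The linear mobilities $\lambda_-=\rho/\mu_-$, $\lambda_+=(1-\rho)/\mu_+$ give Otto's relaxation \cite{O99} of the Muskat problem.

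The following results are the background of this paper.
\begin{itemize}
\item[$(i)$] {\bf Well-posedness and stability:} For $d=2$ and $\mu_-=\mu_+$, A.-V.~Matioc and B.-V.~Matioc \cite{MM19} showed that \eqref{MP} generates a semiflow on $H^s(\T)$, $s\in(3/2,2)$, that solutions persist as long as they are bounded in $H^s(\T)$, and that solutions which are small in $H^2(\T)$ decay at any rate below $c_*$. For the local theory in critical spaces and for general viscosities see \cite{AN23,AMW26,MP26}. Global existence is known under restrictions on the slope or on a critical norm, see e.g. \cite{C19,GGPS19,N22}.
\item[$(ii)$] {\bf Large data:} Smooth stable graphs may overturn and then lose their regularity \cite{CCFGL12,CCFG13}. In the opposite direction, Cameron \cite{C20} proved for $d=3$ and equal viscosities that a periodic classical solution with values in $[0,1]$ is global if its slope stays below $L\geq2$ up to a time of order $L^5\ln L$. Among the works known to us from the literature, this is the closest to ours.
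\item[$(iii)$] {\bf Mixing:} Unstable and turned interfaces can be continued by solutions with a mixing zone \cite{Sz12,Me22,CFM22}. Otto \cite{O99} proposed to describe this zone by entropy solutions to \eqref{P}. Castro, Faraco, and Gebhard \cite{CFG23} constructed such solutions for a short time when $d=2$, $\mu_-=\mu_+$, and the initial interface is analytic. As they point out, the standard existence and uniqueness theory of conservation laws does not apply, because $u$ is no more regular than $\rho$.
\end{itemize}

Our aim is to determine what happens in the long run for arbitrary data, after any amount of overturning and mixing. We write
\[
\theta:=\rho-\one_{[y<0]},\quad S:=\rho(1-\rho),\quad \Phi(\rho):=\int_0^\rho S'\varphi',\quad\Psi(\rho):=\int_0^\rho S'\Gamma'.
\]
If $\theta\in L_1(\Omega)$, the Lax--Milgram lemma provides a unique divergence free field $u=u[\rho]\in L_2(\Omega)$ that satisfies Darcy's law in \eqref{P}, and $\|u\|_2^2\leq C\|\theta\|_1$. The map $\theta\mapsto u$ is continuous from $L_1$ to $L_2$.

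\begin{defn}\label{D}
Let $\nu\geq0$. A solution to \eqref{P} on $[0,T)$ is a weakly-$*$ continuous map $\rho:[0,T)\to L_\infty(\Omega,[0,1])$ such that $\int_\Omega|y||\theta|\,dz$ is locally bounded in time, $\nu\nabla\rho\in L_{2,\rm loc}$, and, with $u=u[\rho]$, both the first equation of \eqref{P} and the inequality
\begin{equation}\label{ENT}
\p_tS+\dv\big(\Phi(\rho)u-\Psi(\rho)n\big)\geq\nu\Delta S+2\nu|\nabla\rho|^2
\end{equation}
hold in the sense of distributions.
\end{defn}

For $\nu>0$, global solutions exist for all the data considered below, see Lemma~\ref{L:A1}. For $\nu=0$ only one entropy inequality is imposed, so that all entropy solutions with finite potential energy are included. Our main result is the following.

\begin{thm}\label{MT1}
There is a constant $C$, depending only on $d$ and $\lambda_\pm$, with the following property. Let $H\geq1$, $T_*:=CH$, $T\in(T_*,\infty]$, and $0\leq\nu_k\to0$. Let $\rho_k$ be solutions to \eqref{P} on $[0,T)$ with $\nu=\nu_k$ and
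\[
\rho_k(0)=\one_{[y<0]}\qquad\text{in $[|y|>H]$}.
\]
Then there are a subsequence and a real-analytic solution $f:[T_*,\infty)\times\T\to\R$ to the Muskat problem \eqref{MP} such that:
\begin{itemize}
\item[$(i)$] {\bf\em Complete separation:} For every $t\in[T_*,T)$, along this subsequence,
\[
\|\rho_k(t)-\one_{[y<f(t)]}\|_{L_1(\Omega)}+\|u[\rho_k(t)]-u[\one_{[y<f(t)]}]\|_{L_2(\Omega)}\to0.
\]
\item[$(ii)$] {\bf\em Universal bounds:} For $t\in[T_*,T)$ we have $\|\nabla f(t)\|_\infty\leq CH/t$ and $1+\beta\p_tf\geq1/2$.
\item[$(iii)$] {\bf\em Global exponential stability:} The mean $\langle f\rangle$ of $f(t)$ is constant, and
\[
\|f(t)-\langle f\rangle\|_{{\rm C}^{5/4}(\T)}\leq Ce^{-c_*(t-T_*)}\qquad\text{for $t\geq T_*$}.
\]
\end{itemize}
In particular, a solution with $\nu=0$ equals $\one_{[y<f(t)]}$ for all $t\in[T_*,T)$.
\end{thm}

Thus, after the time $T_*$, the shape of the mobility curves plays no further role and the dynamics is exactly that of \eqref{MP}.

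\begin{rem}\label{R1}
\begin{itemize}
\item[$(i)$] The order of $T_*$ is optimal. For linear mobilities, the datum equal to $1/2$ in $[|y|<H]$ produces two shocks that meet at time $H/(2\Gamma(1/2))$.
\item[$(ii)$] Neither \eqref{ENT} nor \eqref{MOB} can be dropped. Without \eqref{ENT}, every stack of horizontal pure layers is stationary for $\nu=0$. If $\lambda_-=\rho^2$, the datum in $(i)$ leaves a rarefaction tail below $y=H$ for all times.
\item[$(iii)$] We claim nothing about uniqueness or about the equation satisfied by the limit before the time $T_*$. Accordingly, $f$ may depend on the subsequence.
\end{itemize}
\end{rem}

By a classical solution to \eqref{MP} on $[0,T)$ we mean one with $f\in {\rm C}([0,T)\times\T)\cap {\rm C}^1((0,T)\times\T)$ whose velocity is continuous up to the interface from either side. Our second result is a dichotomy for such solutions.

\begin{thm}[Early breakdown or relaxation]\label{MT2}
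Given $d\geq2$ and $\mu_\pm>0$, there is a constant $C$ such that every classical solution to \eqref{MP}--\eqref{RT} on $[0,T)$ with $T>C(1+\osc f(0))$ extends to a global classical solution to \eqref{MP}--\eqref{RT}. This solution converges to its mean in ${\rm C}^{5/4}(\T)$ at the rate $e^{-c_*t}$.

In the setting of \cite{MM19}, the maximal existence time therefore satisfies
\[
T_+(f_0)\leq C(1+\osc f_0)\qquad\text{or}\qquad T_+(f_0)=\infty,
\]
and the data with $T_+(f_0)=\infty$ form an open subset of $H^s(\T)$.
\end{thm}

Both theorems follow from a local statement, Theorem~\ref{T:reg}, which says that flat solutions are regular. The potential energy is supercritical, no comparison principle is available, and the pressure equation has merely measurable coefficients. We rely on two facts instead.

The first is that \eqref{ENT} acts as a weak Rayleigh--Taylor condition: wherever the dissipation is small, $\rho$ is close to a stable horizontal interface (Section~\ref{S2}). As a result, dilute regions empty in finite time (Section~\ref{S3}), and $\rho$ differs from a Lipschitz subgraph by no more than the dissipation. The second is that a change of the inertial frame only modifies the effective gravity, up to terms that are absorbed by the dissipation. This allows us to improve the flatness scale by scale for any viscosity contrast (Section~\ref{S4}). The main results are deduced in Section~\ref{S5}.

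Several of the techniques are borrowed. The level set iteration is De Giorgi's \cite{DG57}. The scheme of Lipschitz approximation, Caccioppoli inequality, and blow-up comes from the theory of minimal surfaces \cite{Al72}. Moving frames adapted to the drift at each scale were used by Caffarelli and Vasseur \cite{CV10}. The compactness gained from an entropy inequality goes back to Tartar and Murat \cite{Ta79,Mur81}, and analyticity is obtained by Angenent's parameter trick \cite{An90}, as in \cite{MM19}.

\section{The equations in a moving frame}\label{S2}

Throughout, $C$ and $c$ denote positive constants that depend only on $d$ and $\lambda_\pm$. We set $B_s:=(-s,s)^d$, $Q_s:=(-s,0]\times B_s$, and $Q_s(X):=X+Q_s$. The mean over $Q$ is $\langle\,\cdot\,\rangle_Q$, and $w_n:=w\cdot n$. Suprema in time are essential suprema. Note that $cS\leq\Gamma\leq CS$ by \eqref{MOB}.

\subsection*{Approximate solutions}
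An \emph{approximate solution} in a space-time region $\cU$ consists of a function $\rho$ with values in $[0,1]$, fields $u,r_1,r_2\in L_{2,\rm loc}$, a unit vector $m$, and a bounded measurable vector $V=V(t)$, such that $(u+V)/\Lambda+\varphi m$ is a spatial gradient and
\begin{equation}\label{AS}
\left\{\begin{aligned}
&\dv u=0,\\
&\p_t\rho+\dv\big(\varphi u+(\varphi-\rho)V-\Gamma m\big)=\dv r_1,\\
&\p_tS+\dv\big(\Phi u+(\Phi-S)V-\Psi m\big)\geq\dv r_2.
\end{aligned}\right.
\end{equation}
Here $m$ is the true vertical direction, $V$ is the velocity of the frame, and $r:=(r_1,r_2)$ is an error term. We always take $\rho$ weakly continuous in time. A solution to \eqref{P} is an approximate solution with $m=n$, $V=0$, and $r=(\nu\nabla\rho,\nu\nabla S)$.

Given $s>0$, a rotation $R$, and a Lipschitz curve $\gamma$, the class is invariant under the \emph{change of frame}
\begin{equation}\label{FR}
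\begin{gathered}
\hat\rho(t,z)=\rho\big(st,\gamma(st)+sRz\big),\\
\hat u=R^\top(u-\dot\gamma),\quad \hat V=R^\top(V+\dot\gamma),\quad\hat m=R^\top m,\quad\hat r_i=R^\top r_i,
\end{gathered}
\end{equation}
where all right-hand sides are evaluated at the same point. The substitution $(\rho,u)(t,z)\mapsto(1-\rho,-u)(t,-z)$, $V\mapsto-V$ exchanges the two fluids and their mobilities. Every statement about the heavy fluid therefore has a counterpart for the light one.

The \emph{effective gravity} and the \emph{tilt} are
\[
e(t):=m+\beta V(t),\qquad\tau:=|m-n|+(1+|\beta|)\|V\|_\infty,
\]
so that $|e-n|\leq\tau$. We always assume $\tau\leq1/2$. After adding $\mu_+V\cdot z$ to the pressure we have
\begin{equation}\label{AS2}
\frac u\Lambda+\varphi e+J_1=-\nabla p,\qquad \p_t\rho+\dv(\varphi u-\Gamma e+J_2)=\dv r_1,
\end{equation}
where $J_1:=(1/\Lambda-\mu_+-\beta\varphi)V$ and $J_2:=(\varphi-\rho+\beta\Gamma)V$. Both vanish when $\rho\in\{0,1\}$, and hence
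\begin{equation}\label{J}
|J_1|+|J_2|\leq C\tau S.
\end{equation}

\subsection*{Regions of small dissipation}
Put $D:=|u|^2+S+|r|^2$.

\begin{lemma}\label{L:rig}
There is $\delta\in(0,1/2)$ such that each approximate solution in $Q_1$ with $\tau\leq\delta$ and $\langle D\rangle_{Q_1}\leq\delta$ satisfies $\langle|\rho-\one_{[y<y_0]}|\rangle_{Q_1}\leq2^{-d-8}$ for some $y_0\in\R$.
\end{lemma}
\begin{proof}
Consider a sequence with $\tau_k\to0$ and $D_k\to0$ in $L_1(Q_1)$. We have $\varphi=\rho+O(S)$ and $\Psi=\Psi(1)\rho+O(S)$, where $\Psi(1)=2\int_0^1\Gamma>0$.

By \eqref{AS}, $\p_t\rho_k\to0$ in $H^{-1}(Q_1)$. Since $\rho_kn$ differs from a gradient by a field tending to $0$ in $L_2$, also $\nabla_x\rho_k\to0$ in $H^{-1}(Q_1)$. The inequality in \eqref{AS} shows that $-\p_y\rho_k$ is the sum of a nonnegative measure and a term tending to $0$ in $H^{-1}(Q_1)$. These measures are locally bounded, because $\rho_k$ is bounded.

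Hence $\nabla_{t,z}\rho_k$ is precompact in $W^{-1}_{\alpha,\rm loc}$ for $\alpha>1$ close to $1$, and so $\rho_k$ is precompact in $L_1(Q_1)$. Every limit takes values in $\{0,1\}$, is independent of $(t,x)$, and is nonincreasing in $y$. The claim follows by contradiction.
\end{proof}

We call $X\in\cU$ an \emph{$s$-regular point} if it is a Lebesgue point of $\rho$, $Q_s(X)\subset\cU$, and $\langle D\rangle_{Q_{s'}(X)}\leq\delta$ for all $s'\leq s$. It is called \emph{heavy} if $\rho(X)>1/2$, and \emph{light} otherwise.

\begin{lemma}\label{L:den}
Let $\tau\leq\delta$.
\begin{itemize}
\item[$(i)$] If $X$ is $s$-regular and heavy, then $\langle\rho\rangle_{Q_{s'}(X)}\geq1/3$ for all $s'\leq s$. If it is $s$-regular and light, these means are at most $2/3$.
\item[$(ii)$] If $(t,x,y)$ is heavy, $(t,x',y')$ is light, both are $s$-regular, and $y-y'\leq s/2$, then $y-y'\leq|x-x'|$.
\end{itemize}
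\end{lemma}
\begin{proof}
Let $X=(t,x,y)$ be $s$-regular and $2l\leq s$. Lemma~\ref{L:rig}, rescaled to $Q_{2l}(X)$, gives $y_0$ such that the mean of $|\rho-\one_{[y<y_0]}|$ is at most $2^{-7}$ on each subcube of half the size. If $\langle\rho\rangle_{Q_l(X)}\geq1/3$, it follows that $y_0\geq y-0.35\,l$, and then $\langle\rho\rangle_{Q_{2l}(X)}\geq0.41-2^{-7}>1/3$. Starting from small $l$ and doubling, we obtain $(i)$ for heavy points. Light points are treated in the same way.

If $l:=y-y'>|x-x'|$ in $(ii)$, then $Q_{2l}(X)$ contains the cubes of size $l$ at both points. By $(i)$ we get $y-0.35\,l\leq y_0\leq y'+0.35\,l$, which is impossible.
\end{proof}

\subsection*{Perturbations of an inclined plane}
For an approximate solution in $Q_1$ we write $e=a+bn$ with $a(t)\perp n$, and we introduce
\[
W:=u+\lambda_-(\rho)a,\qquad q:=p+b\min\{y,0\}.
\]
The field $W$ vanishes for the shear flow along the inclined interface $[y=0]$. Let
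\[
\theta_\varphi:=\varphi(\rho)-\one_{[y<0]}=\theta+O(S),\qquad\theta_\lambda:=\lambda_-(\rho)-\one_{[y<0]}/\mu_-=\theta/\mu_-+O(S),
\]
and note that $S\leq|\theta|$. Since $\varphi\lambda_-+\Gamma=\lambda_-$, the equations \eqref{AS2} become
\begin{gather}
\dv W=a\cdot\nabla\theta_\lambda,\qquad \nabla q=-W/\Lambda-b\theta_\varphi n-J_1,\label{W1}\\
\p_t\theta+\dv\big((\varphi-1)W-b\Gamma n+J_2\big)=\dv r_1.\label{W2}
\end{gather}
We shall use the quantities
\[
E(t):=\int_{B_1}|y||\theta|\,dz,\qquad P(t):=\min_{\alpha\in\R}\int_{B_1}|q-\alpha|^2\,dz,
\]
as well as the \emph{excess} $\cE$ and, for $\sigma>0$, the \emph{defect} $\omega_\sigma$:
\begin{align*}
\cE&:=\sup_tE(t)+\int_{Q_1}(|W|^2+S)+\sup_t\|W(t)\|_{L_2(B_1)}^6,\\
\omega_\sigma&:=\int_{Q_1}|r|^2+\sup_t\int_{B_1\cap[|y|>\sigma]}|\theta|\,dz.
\end{align*}
As $|\theta|\leq1$, we have $(\int|\theta|\,dy)^2\leq4\int|y||\theta|\,dy$. Consequently
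\begin{equation}\label{TH}
\Big\|\int_{-1}^1|\theta|\,dy\Big\|_{L_2}\leq2\sqrt E,\qquad\int_{B_1}|\theta\psi|\,dz\leq C\sqrt E\,\|\psi\|_{H^1(B_1)}.
\end{equation}
In particular $\|\theta\|_1\leq C\sqrt E$. Moreover $P\leq C\|\nabla q\|_{H^{-1}}^2$, so \eqref{W1} gives
\begin{equation}\label{PO}
P\leq C\big(E+\|W\|_{L_2(B_1)}^2\big).
\end{equation}

\section{The sedimentation of dilute regions}\label{S3}

We show that a small amount of heavy fluid cannot cross a slowly moving, nearly horizontal barrier from below. Let $\M$ be either $\R^d$ or $\Omega$.

\begin{prop}\label{P:sed}
There is $\sigma_0\in(0,\delta)$, and for all $T>0$ and $\eta\in(0,1]$ there is $M>0$, such that the following holds. Let $\phi:(-\infty,0]\times\M\to\R$ have Lipschitz constant at most $2$, and let $\cU:=[\phi>0]$ be bounded in the space variable. Consider an approximate solution in $\cU$ with $\tau\leq\sigma_0$, with $\rho=0$ for $t<-T$, and with
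\[
\sup_t\int_{[\phi(t)>0]}\big(\rho+|u-v(t)|^2\big)\,dz\leq M\qquad\text{for some $v(t)$ with $|v|\leq\sigma_0$}.
\]
Put $\cU':=\cU\cap[|\p_t\phi|+|\nabla\phi-n|>\sigma_0]$ and
\[
\omega:=\int_{\cU}(|r|+|r|^2)+\int_{\cU'}\rho(1+|u|).
\]
Then, for each $\alpha>0$, we have $\sup_t\int_{[\phi(t)>3\eta]}\rho\,dz\leq\alpha$ as soon as $\omega$ is below a positive threshold that depends only on $\alpha$, $T$, and $\eta$.
\end{prop}
\begin{proof}
Constants denoted by $K$ may also depend on $\sigma_0$, $T$, and $\eta$. Let $l_j:=(3-2^{1-j})\eta$, $\ell_j:=(l_{j+1}-l_j)/4$, and
\[
M_j:=\sup_t\int_{[\phi(t)>l_j]}\rho(1+|u|^2)\,dz.
\]
Then $M_0\leq5M$. We prove by induction that
\begin{equation}\label{IND}
M_j\leq5M\,8^{-dj},
\end{equation}
provided that $M$ is small, independently of $j$, and that $\omega$ is small, depending on $j$. Assume \eqref{IND} up to the index $j$, and write $\ell:=\ell_j$. We may suppose that $M_j>0$.\medskip

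\noindent{\em Step 1: The velocity.} By \eqref{AS2}, $\mu_+u+F=-\nabla p$, where
\[
F:=(1/\Lambda-\mu_+)u+\varphi e+J_1,\qquad|F|\leq C\rho(1+|u|).
\]
Let $-\mu_+\cK$ be the orthogonal projection of $L_2(\M)$ onto the divergence free fields. Off the diagonal, its kernel is bounded by $C\,{\rm dist}(z,z')^{-d}$. We put
\[
F_i:=F\one_{[\phi>l_i]},\qquad w:=\cK F_j,\qquad h:=u-w.
\]
The field $u-v-\cK F_0$ is harmonic in $[\phi(t)>l_0]$, and its $L_2$-norm there is at most $C\sqrt M$. For $i<j$, the support of $F_i-F_{i+1}$ has distance at least $\ell_{i+1}/2$ from $[\phi(t)>l_j+\ell]$. Hence, for small $M$,
\begin{equation}\label{h}
|h|\leq\sigma_0+K\sqrt M+C\sum_{i<j}\ell_{i+1}^{-d}M_i\leq2\sigma_0\qquad\text{in $[\phi>l_j+\ell]$}.
\end{equation}

Let $0\leq\chi\leq1$ vanish outside $[\phi>l_j+\ell]$ and have Lipschitz constant at most $2/\ell$. The kernel of the commutator $[\chi,\cK]$ is bounded by $C\min\{\ell^{-1}|z-z'|^{1-d},|z-z'|^{-d}\}$, a function whose norm in $L_{2d/(2d-1)}$ is at most $C/\ell$. The inequalities of Young and H\"older show that $Z:=\chi w-\cK(\chi F)$ satisfies
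\begin{equation}\label{Z}
\|Z\|_2^2\leq C\ell^{-2}\|F_j\|^2_{2d/(d+1)}\leq C\ell^{-2}M_j^{1+1/d}.
\end{equation}
Since $\mu_+\cK(\chi F)+\chi F$ is orthogonal to $\cK(\chi F)$, we have
\[
\int\chi^2(\mu_+w+F)\cdot w\,dz\leq C\|Z\|_2\big(\|Z\|_2+\|\chi w\|_2+\|\chi\rho\|_2\big).
\]
On the other hand, \eqref{J} and \eqref{h} give $(\mu_+w+F)\cdot w=|w|^2/\Lambda+\varphi w_n+O(\sigma_0\rho|w|)$ where $\chi>0$. For small $\sigma_0$ and almost every $t$ we conclude that
\begin{equation}\label{EL}
\int\chi^2\Big(\frac{|w|^2}{2\Lambda}+\varphi w_n\Big)dz\leq C\sigma_0\int\chi^2\rho\,dz+K\ell^{-2}M_j^{1+1/d}.
\end{equation}

\noindent{\em Step 2: The potential energy above the barrier.} Let $\chi_0$ be the piecewise linear function that increases from $0$ at $l_j+\ell$ to $1$ at $l_j+2\ell$, and let $\chi:=\chi_0(\phi)$. We test the conservation law in \eqref{AS2} with $\int_0^\phi\chi_0^2$, which is at least $\ell$ in $[\phi>l_j+3\ell]$. The resulting integrand is
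\[
\chi^2\big(\rho\,\p_t\phi+(\varphi u-\Gamma e+J_2-r_1)\cdot\nabla\phi\big).
\]
It is bounded above by
\[
\chi^2\big(\varphi w_n-\Gamma+C\sigma_0\rho(1+|w|)\big)+C|r|+C\rho(1+|u|)\one_{\cU'}.
\]
Together with \eqref{EL}, this yields
\begin{equation}\label{DG}
\begin{aligned}
\ell\sup_t\int_{[\phi>l_j+3\ell]}\rho\,dz&+\int_{\cU}\chi^2(|w|^2+S)\\
&\leq C\sigma_0\int_{\cU}\chi^2\rho+K\ell^{-2}M_j^{1+1/d}+C\omega.
\end{aligned}
\end{equation}

\noindent{\em Step 3: The dissipation controls the mass.} Let $s:=M_j^{1/d}$. The oscillation of $\chi$ on a cube $Q_s(X)$ is at most $\vartheta_0:=Cs/\ell$. Let $\vartheta\geq\vartheta_0$, and let $X$ be a Lebesgue point with $\rho(X)>1/2$ and $\chi(X)>2\vartheta$. Then $Q_s(X)\subset[\chi>\vartheta]$ and $\langle\rho\rangle_{Q_s(X)}\leq2^{-d}<1/3$. By Lemma~\ref{L:den}, $X$ is not $s$-regular.

If $16\sigma_0^2\leq\delta$, it follows from \eqref{h} that the mean of $|w|^2+S+|r|^2$ exceeds $\delta/4$ on some cube $Q_{s'}(X)$ with $s'\leq s$. The weak type estimate for the maximal function now gives
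\[
\big|[\rho>1/2]\cap[\chi>2\vartheta]\big|\leq C\int_{[\chi>\vartheta]}(|w|^2+S+|r|^2).
\]
We multiply by $\vartheta$, integrate over $\vartheta\geq\vartheta_0$, and use that $\rho\leq2S$ where $\rho\leq1/2$. The result is
\[
\int_{\cU}\chi^2\rho\leq C\int_{\cU}\chi^2(|w|^2+S)+C\omega+CT\vartheta_0^2M_j.
\]
We fix $\sigma_0$ so small that the first term on the right is absorbed in \eqref{DG}. Thus
\[
\sup_t\int_{[\phi>l_j+3\ell]}\rho\,dz\leq K\ell^{-3}\big(M_j^{1+1/d}+\omega\big).
\]
The same bound holds for $\sup_t\int_{[\phi>l_{j+1}]}|w|^2\,dz$. This follows from \eqref{EL}, applied with the cutoff that increases from $0$ to $1$ between the levels $l_j+3\ell$ and $l_{j+1}$. Hence $M_{j+1}\leq K8^j(M_j^{1+1/d}+\omega)$. This gives \eqref{IND} for $j+1$ when $2K8^d(5M)^{1/d}\leq1$ and $\omega$ is small.
\end{proof}

\begin{cor}\label{C:conf}
There is $\sigma_1\in(0,1/12)$ such that for $0<\eta<\sigma\leq\sigma_1$ there exists $M(\eta)>0$ with the following property. If a sequence of approximate solutions in $Q_1\cap[|y|>\eta]$ satisfies
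\[
\tau\leq\sigma,\qquad\sup_t\int(|\theta|+|W|^2)\,dz\leq M(\eta),\qquad\omega_\sigma\to0,
\]
with all integrals restricted to this region, then
\[
\sup_{t>-1/4}\int_{B_{1/4}\cap[|y|>4\eta]}|\theta|\,dz\to0.
\]
\end{cor}
\begin{proof}
Let $N:=\max\{|t|,|x_1|,\ldots,|x_{d-1}|\}$ and
\[
\phi:=\min\big\{y-\eta-8\sigma(N-1/4)_+,\ 1/2-\max\{N,y\}\big\}.
\]
In $[\phi>0]\cap[y\leq\sigma]$ we have $N<3/8$, and the first entry of the minimum is the smaller one. Thus $\cU'\subset[y>\sigma]$ if $\sigma_1$ is small, and so $\omega\to0$. Furthermore $|u|\leq|W|+C\rho$, and $[\phi>3\eta]$ contains $Q_{1/4}\cap[y>4\eta]$. Proposition~\ref{P:sed} with $v=0$ gives the claim for $y>0$. For $y<0$ we exchange the fluids and take $v=a/\mu_-$.
\end{proof}

\section{The improvement of flatness}\label{S4}

We first approximate $\rho$ by a subgraph, with an error that is linear in the dissipation. Let $I:=(-3/4,3/4)^{d-1}$.

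\begin{lemma}\label{L:lip}
There is $\sigma_2>0$ such that, for every approximate solution in $Q_1$ with $\tau+\sup_tE\leq\sigma_2$, there is a measurable function $g:(-1/2,0)\times I\to[-1/100,1/100]$ with $|\nabla_xg|\leq1$ and
\begin{equation}\label{LIP}
\int_{-1/2}^0\int_{B_{3/4}}|\rho-\one_{[y<g]}|\,dz\,dt\leq C\int_{Q_1}(|W|^2+S+|r|^2).
\end{equation}
\end{lemma}
\begin{proof}
For small $\sigma_2$ we have $|u|^2\leq2|W|^2+\delta/2$. By the maximal inequality, the set of points of $(-1/2,0)\times B_{3/4}$ that are not $\frac14$-regular has measure bounded by the right-hand side of \eqref{LIP}.

Since $\|\theta(t)\|_1\leq C\sqrt{\sigma_2}$, Lemma~\ref{L:den}~$(i)$ with $s'=1/100$ shows that regular heavy points satisfy $y\leq1/100$ and regular light points satisfy $y\geq-1/100$. Let $g(t,x)$ be the larger of $-1/100$ and the essential supremum of $y'-|x-x'|$ over all $(x',y')$ for which $(t,x',y')$ is regular and heavy. Almost every regular heavy point lies below the graph of $g$. By Lemma~\ref{L:den}~$(ii)$, almost every regular light point lies above it. At all these points $|\rho-\one_{[y<g]}|\leq2S$.
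\end{proof}

The energy balance near an inclined plane contains the term $\int\theta_\lambda\,a\cdot\nabla q$. The Cauchy--Schwarz inequality is too crude for it, since $\|\theta\|_2^2$ is of the order $\sqrt E$ rather than $E$. We estimate this term by means of Lemma~\ref{L:lip}.

\begin{lemma}\label{L:cac}
Under the assumptions of Lemma~\ref{L:lip} we have
\begin{equation}\label{H12}
\int_{-1/2}^0\|g(t)\|^2_{H^{1/2}(I)}\,dt\leq C\sup_tE+C\int_{Q_1}(|W|^2+S+|r|^2).
\end{equation}
Moreover,
\begin{equation}\label{C1}
\begin{aligned}
\sup_{t>-1/4}\int_{B_{1/4}}&|y||\theta|\,dz+\int_{Q_{1/4}}(|W|^2+S)\\
&\leq C\int_{-1}^0(E+P)\,dt+C\tau\int_{Q_1}(|W|^2+S)+C\int_{Q_1}(|r|+|r|^2),
\end{aligned}
\end{equation}
and, for almost all $t>-1/4$,
\begin{equation}\label{C2}
\int_{B_{1/4}}|W|^2\,dz\leq C\big(\sqrt E+P\big).
\end{equation}
\end{lemma}
\begin{proof}
We normalize the pressure so that $\|q\|_{L_2(B_1)}^2=P$, and we set
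\[
\cF(t):=E+\int_{B_1}|W|^2\,dz+\int_{B_{3/4}}|\rho-\one_{[y<g]}|\,dz.
\]
Note that $S\leq|\rho-\one_{[y<g]}|$. Let $\zeta(t,z)\in[0,1]$ be smooth, equal to $1$ on $Q_{1/4}$, and supported in $Q_{1/2}$.\medskip

\noindent{\em Step 1: Traces on the graph.} By \eqref{W1},
\[
\|\nabla p+b\one_{[y<g]}n\|^2_{L_2(B_{3/4})}\leq C\cF.
\]
We apply the trace theorem to $p$ above the Lipschitz graph of $g$, and to $p+by$ below it. It shows that the $H^{1/2}(I)$-seminorms of $p(\cdot,g)$ and of $p(\cdot,g)+bg$ are at most $C\sqrt\cF$. The same is then true for $g$ and for $q(\cdot,g)=p(\cdot,g)+b\min\{g,0\}$.

Let $\theta_g:=\one_{[y<g]}-\one_{[y<0]}$. Then $\|g\|_2^2=2\int|y||\theta_g|\,dz\leq C\cF$. Also, $|q(x,g(x))|\leq C\int(|q|+|W|+|\theta|)\,dy$ by \eqref{W1}. In view of \eqref{TH} we obtain
\begin{equation}\label{TR}
\|g\|^2_{H^{1/2}(I)}\leq C\cF,\qquad\|q(\cdot,g)\|^2_{H^{1/2}(I)}\leq C(\cF+P).
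\end{equation}
Together with \eqref{LIP}, this proves \eqref{H12}.

Next, $|\theta_\lambda-\theta_g/\mu_-|\leq C|\rho-\one_{[y<g]}|$ and $|\nabla_xq|\leq C(|W|+S)$, while
\[
\int\theta_g\nabla_x(\zeta^2q)\,dz=-\int_I(\zeta^2q)(x,g(x))\,\nabla g(x)\,dx.
\]
The duality between $H^{1/2}$ and $H^{-1/2}$ and \eqref{TR} therefore give
\begin{equation}\label{TILT}
\Big|\int\theta_\lambda\,a\cdot\nabla(\zeta^2q)\,dz\Big|\leq C\tau(\cF+P).
\end{equation}

\noindent{\em Step 2: Darcy's law.} We multiply the second equation in \eqref{W1} by $\zeta^2W$ and use the first one. This gives
\begin{equation}\label{ID}
\int\zeta^2\Big(\frac{|W|^2}\Lambda+b\theta_\varphi W_n+J_1\cdot W\Big)dz=\int\Big(2\zeta q\,W\cdot\nabla\zeta-\theta_\lambda\,a\cdot\nabla(\zeta^2q)\Big)dz.
\end{equation}
Young's inequality and $\|\theta\|_2^2\leq C\sqrt E$ yield \eqref{C2}. Using \eqref{TILT} instead, we get
\begin{equation}\label{ID2}
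\int\zeta^2\theta_\varphi W_n\,dz\leq-c\int\zeta^2|W|^2\,dz+CP+C\tau\cF.
\end{equation}

\noindent{\em Step 3: The conservation law.} We test \eqref{W2} with $\zeta^2y$ and write $\varphi-1=\theta_\varphi-\one_{[y>0]}$. By \eqref{W1},
\[
\int\one_{[y>0]}W\cdot\nabla(\zeta^2y)\,dz=\int\theta_\lambda\,a\cdot\nabla(\zeta^2y_+)\,dz=O(E).
\]
The other terms that contain a derivative of $\zeta$ and not $r$ are bounded by $C\int|y||\theta|(1+\zeta|W|)\,dz$. For small $\tau$ we arrive at
\begin{align*}
\frac d{dt}\int\zeta^2|y||\theta|\,dz&\leq\int\zeta^2(\theta_\varphi W_n-cS)\,dz\\
&\quad+CE+C\sqrt E\,\|\zeta W\|_2+C\int_{B_1}|r|\,dz.
\end{align*}
We insert \eqref{ID2}, integrate in time, and use \eqref{LIP} to obtain \eqref{C1}.
\end{proof}

We can now prove that the excess decays in a suitably chosen frame.

\begin{prop}\label{P:dec}
There are $\kappa\in(0,1/128)$, $\sigma_3>0$, and $C_1$ with the following property. Let $0<\e\leq\sigma\leq\sigma_3$, and consider an approximate solution in $Q_1$ with
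\[
\tau\leq\sigma,\qquad\cE\leq\e^2,\qquad\omega_\sigma\leq\e^6.
\]
Then there are a rotation $R$ and a Lipschitz curve $\gamma:[-1/4,0]\to\R^d$ with
\begin{equation}\label{GB}
\gamma(0)\in\R m,\qquad\|\gamma\|_\infty+|R-{\rm id}|\leq C_1\e,\qquad\|\dot\gamma\|_\infty\leq C_1\e^{1/3},
\end{equation}
such that the excess in the frame \eqref{FR} with $s=\kappa$ is at most $\kappa^{1/2}\e^2$.
\end{prop}
\begin{proof}
It suffices to find $\kappa$ and $C_1$ such that every sequence satisfying the assumptions with $\sigma_k\to0$ has a subsequence that satisfies the conclusion. We pass to subsequences freely and mostly omit the index $k$. The constants $C$ below depend neither on the sequence nor on $\kappa$.\medskip

\noindent{\em Step 1: Convergence of the height.} Let $g_k$ be given by Lemma~\ref{L:lip}, truncated at $\pm\sigma_k$. Since $\omega_\sigma\leq\e^6$, the left-hand sides of \eqref{LIP} and \eqref{H12} are still at most $C\e^2$. Distinguishing between $|y|\leq\sigma$ and $|y|>\sigma$, we get
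\begin{equation}\label{SM}
\int_{-1/2}^0\int_I\Big(\int_{-1}^1|\rho-\one_{[y<g_k]}|\,dy\Big)^2dx\,dt\leq C\sigma\e^2+C\e^6=o(\e^2).
\end{equation}
Let $\chi(y)$ be a cutoff that equals $1$ near $0$, and put $\Theta:=\int\chi\theta\,dy$. By \eqref{TH} and \eqref{W2}, $\Theta/\e$ is bounded in $L_\infty(L_2)$ and $\p_t\Theta/\e$ is bounded in $L_2(H^{-1})$. Hence $\Theta/\e$ is precompact in $L_2(H^{-1})$, and by \eqref{SM} so is $g_k/\e$. Since $g_k/\e$ is bounded in $L_2(H^{1/2})$, we may assume that
\[
g_k/\e_k\to G\quad\text{in $L_2((-1/2,0)\times I)$},\qquad\sup_t\|G(t)\|_2\leq2.
\]
By \eqref{SM}, $\e^{-1}\int_{-1/2}^{1/2}\theta_\varphi\,dy$ has the same limit. From now on $G$ is restricted to $(-1/2,1/2)^{d-1}$ and extended by zero.\medskip

\noindent{\em Step 2: Expansion of the pressure.} Let $B:=B_{1/2}$ and $\Lambda_0:=\Lambda(\one_{[y<0]})$. Let $q^\circ(t)\in H_0^1(B)$ be such that $q-q^\circ$ is layered harmonic in the sense of Lemma~\ref{L:A2}. Given $\psi\in L_2(B)$, let $\phi\in H^1_0(B)$ solve $-\dv(\Lambda_0\nabla\phi)=\psi$. By \eqref{W1},
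\begin{align*}
\int_Bq^\circ\psi\,dz&=-b\int_B\theta_\varphi\Lambda_0\p_y\phi\,dz\\
&\quad+\int_B\Big(\Big(1-\frac{\Lambda_0}\Lambda\Big)W-\theta_\lambda a-\Lambda_0J_1\Big)\cdot\nabla\phi\,dz.
\end{align*}
We use the regularity of $\phi$ from Lemma~\ref{L:A2}. We have $|1-\Lambda_0/\Lambda|\leq C|\theta|$ and $\|\theta\nabla\phi\|_2\leq C\|\theta\|_{2d}\|\psi\|_2$. Together with \eqref{J} and \eqref{TH}, this shows that the last integral is $o(1)(\|W\|_2+\e)\|\psi\|_2$. In the first integral on the right we replace $\Lambda_0\p_y\phi\in H^1(B)$ by its trace on $[y=0]$. The error is at most
\[
C\Big\|\int|y|^{1/2}|\theta|\,dy\Big\|_{L_2}\|\psi\|_2\leq C(\sqrt\sigma\,\e+\e^3)\|\psi\|_2.
\]
Define $\cL G(t)\in L_2(B)$ by $\int_B(\cL G)\psi\,dz=-\int G\,\Lambda_0\p_y\phi|_{y=0}\,dx$. We have shown that
\[
q^\circ/\e\to\cL G\quad\text{in $L_2((-1/2,0)\times B)$},\qquad\sup_t\|q^\circ\|_2=o(\e^{1/3}).
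\]

The function
\begin{equation}\label{qs}
q_*:=\mp c_*\mu_\pm e^{-|y||\nabla|}G\qquad\text{for $\pm y>0$}
\end{equation}
is harmonic off $[y=0]$. It jumps by $-G$ across this plane, while $\Lambda_0\p_yq_*$ does not jump. By Green's formula, $\cL G-q_*$ is layered harmonic. Recalling \eqref{PO}, we arrive at
\begin{equation}\label{EXP}
q=\e q_*+h_k+\varrho_k,\qquad\|h_k(t)\|_{L_2(B)}\leq C\big(\|W(t)\|_2+\e\big).
\end{equation}
Here $h_k(t)$ is layered harmonic, and $\varrho_k$ is $o(\e)$ in $L_2(L_2(B))$ and $o(\e^{1/3})$ in $L_\infty(L_2(B))$. The functions $h_k/\e$ may oscillate in time, and we only know that they have a weak limit $h$.\medskip

\noindent{\em Step 3: The limit equation.} The fields $W/\e$ converge weakly in $L_2$. By \eqref{W1}, the limit is divergence free and equals $-\Lambda_0\nabla(q_*+h)$ off $[y=0]$. In \eqref{W2} we have $\varphi-1\to-\one_{[y>0]}$ in $L_2$ and $(\Gamma+|J_2|+|r_1|)/\e\to0$ in $L_1$. Dividing by $\e$ and passing to the limit, we get
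\begin{equation}\label{LIN}
\p_tG=-\Lambda_0\p_y(q_*+h)|_{y=0}=-c_*|\nabla|G-\Lambda_0\p_yh|_{y=0}
\end{equation}
in $(-1/2,0)\times(-1/2,1/2)^{d-1}$. By Lemmas~\ref{L:A2} and \ref{L:A3}, $G$ is bounded by $C$ in $L_\infty({\rm C}^4)$ for $t\geq-1/4$ and $x\in(-1/4,1/4)^{d-1}$. Hence $q_*$ is bounded in ${\rm C}^3$ on both halves of $B_{1/8}$, and $\nabla\p_tG(\cdot,0)$ is bounded in $L_2(-1/4,0)$. With $\xi:=\nabla G(0,0)$ it follows that
\begin{equation}\label{TAY}
\begin{gathered}
|\nabla G(t,0)-\xi|\leq C|t|^{1/2},\\
|G(t,x)-G(t,0)-\xi\cdot x|\leq C\big(|x|^2+|t|^{1/2}|x|\big).
\end{gathered}
\end{equation}

\noindent{\em Step 4: The new frame.} Consider the function
\[
\e q_*+h_k-\e\big(G(t,0)+\nabla G(t,0)\cdot x\big)\one_{[y<0]}.
\]
At $z=0$ its value, its horizontal gradient, and its flux $\Lambda_0\p_y$ are the same from both sides. Its one-sided first order Taylor polynomials therefore have the form
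\[
\alpha(t)-\mu_+U(t)\cdot z-\beta U_n(t)\min\{y,0\}
\]
with some $U(t)\in\R^d$. By \eqref{EXP}, $\|U\|_{L_2}\leq C\e$ and $\|U\|_\infty\leq C\e^{1/3}$. By \eqref{LIN}, $U_n/\e$ converges weakly to $\p_tG(\cdot,0)$. We define
\[
\gamma(t):=\e G(0,0)m+\int_0^tU(t')\,dt',
\]
and we choose a rotation $R$ with $|R-{\rm id}|\leq C\e$ that maps $n$ to the unit vector in the direction of $(-\e\xi,1)$. Then \eqref{GB} holds, and $\gamma_n/\e\to G(\cdot,0)$ uniformly.

Let $s:=4\kappa$, and denote the quantities in the frame \eqref{FR} by a hat. In the old coordinates, the new cube $B_1$ lies in $B_{2s}$, and the new reference plane is the graph of an affine function
\[
L_k(t,x)=\e\big(G(t,0)+\xi\cdot x\big)+o(\e).
\]
We have $\hat\tau\to0$ and $|\hat W|\leq|W|+C|U|+C\e$. With constants $C_s$ that depend on $s$, it follows that
\begin{equation}\label{CR}
\sup_t\hat E+\int_{Q_1}(|\hat W|^2+\hat S)\leq C_s\e^2,\qquad\int_{Q_1}(|\hat r|+|\hat r|^2)\leq C_s\e^3.
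\end{equation}
By \eqref{LIP} and the bound on $\omega_\sigma$, replacing $\rho$ by $\one_{[y<g_k]}$ changes $\int\hat E\,dt$ by at most $C_s(\sigma\e^2+\e^6)$. Step~1 and \eqref{TAY} then give
\begin{equation}\label{NE}
\int_{-1}^0\hat E\,dt\leq\frac{C}{s^{d+2}}\int_{-s}^0\int_{(-2s,2s)^{d-1}}(g_k-L_k)^2\,dx\,dt+o(\e^2)\leq Cs\e^2+o(\e^2).
\end{equation}

It remains to estimate the new pressure. In the old coordinates, and with $\hat y:=(z-\gamma)\cdot Rn$, we have
\[
s\hat q=q+\mu_+U\cdot z+\hat b\min\{\hat y,0\}-b\min\{y,0\}
\]
up to a function of $t$. Here $\hat b=(e+\beta U)\cdot Rn=b+\beta U_n+o(\e)$ and $\hat y=y-L_k+O(\e^2)$. Hence, up to an error that is $o(\e)$ in $L_\infty(L_2)$,
\[
s\hat q=q+\mu_+U\cdot z+\beta U_n\min\{y,0\}-L_k\one_{[y<0]}.
\]
By \eqref{EXP}, \eqref{TAY}, and the choice of $U$, we obtain in $B_{2s}$, for $|t|\leq s$,
\[
|s\hat q-\alpha(t)|\leq Cs^2\big(\|W(t)\|_2+\e\big)+Cs^{3/2}\e+|\tilde\varrho_k|,
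\]
where $\tilde\varrho_k$ obeys the same bounds as $\varrho_k$. Therefore
\begin{equation}\label{NP}
\int_{-1}^0\hat P\,dt\leq Cs\e^2+o(\e^2),\qquad\sup_t\hat P\leq Cs^2\e^{2/3}+o(\e^{2/3}).
\end{equation}

We insert \eqref{CR}--\eqref{NP} into \eqref{C1}--\eqref{C2} and rescale $Q_{1/4}$ to $Q_1$. The excess at the scale $\kappa$ is then at most $C\kappa\e^2+o(\e^2)$. It remains to fix $\kappa$ with $C\kappa<\kappa^{1/2}$.
\end{proof}

Iterating Proposition~\ref{P:dec} together with Corollary~\ref{C:conf}, we obtain the local regularity theorem. We fix $\sigma:=\min\{\sigma_1,\sigma_3,\kappa/10\}$.

\begin{thm}[Flatness implies regularity]\label{T:reg}
There is $\e_0>0$ such that the following holds. Let $\rho_k$ be approximate solutions in $Q_1$ with $m=n$, $V=0$, $\cE\leq\e^2\leq\e_0^2$, and $\omega_{\sigma/2}\to0$. If $\rho_k(0)$ converges weakly-$*$ to $\rho_*$, then
\[
\rho_*=\one_{[y<f]}\quad\text{in $B_{1/4}$},\qquad\text{where}\quad\|f\|_{{\rm C}^{5/4}([-1/4,1/4]^{d-1})}\leq C\e.
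\]
\end{thm}
\begin{proof}
Fix $x_0\in[-1/4,1/4]^{d-1}$. The zeroth frame is centered at $(x_0,0)$ and has scale $1/2$. Its excess is at most $(C_2\e)^2$ for some constant $C_2$. Put $\epsilon_j:=C_2\e\kappa^{j/4}$ and $s_j:=\kappa^j/2$. We claim that, for each $j$ and all large $k$, there is a frame of scale $s_j$ in which
\[
\cE\leq\epsilon_j^2,\qquad\tau\leq C\sum_{i<j}\epsilon_i^{1/3}\leq\sigma,\qquad\omega_\sigma\to0\quad\text{as $k\to\infty$}.
\]
Given the $j$-th frame, Proposition~\ref{P:dec} applies for large $k$ and provides the next one, with the required bounds on $\cE$ and $\tau$. If $\e_0$ is small, the part $[|y|>\sigma]$ of the new cylinder lies in the part $Q_{1/4}\cap[|y|>\kappa\sigma/2]$ of the old one. Moreover, Corollary~\ref{C:conf} applies in the old frame with $\eta=\kappa\sigma/8$. Hence the new defect tends to zero, and the claim follows.

Along a diagonal subsequence, the centers and the normals of these frames at time $0$ converge to points $z_j$ and unit vectors $n_j$. By \eqref{GB}, the points $z_j$ lie on the vertical line through $(x_0,0)$, and
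\[
|z_{j+1}-z_j|\leq C\e s_j^{5/4},\qquad|n_{j+1}-n_j|\leq C\e s_j^{1/4}.
\]
Let $\mathcal H_j:=[(z-z_j)\cdot n_j<0]$. On the ball $[|z-z_j|<s_j]$, the $L_1$-distance between $\rho_*$ and $\one_{\mathcal H_j}$ is at most $C\e s_j^{d+1/4}$. The two functions coincide at the points of this ball whose distance from $\p\mathcal H_j$ exceeds $\sigma s_j$.

Write $\lim z_j=:(x_0,f(x_0))=:z_\infty$, and let $[y<A_{x_0}(x)]$ be the limit of the half-spaces $\mathcal H_j$. Then $|f(x_0)|+|\nabla A_{x_0}|\leq C\e$ and
\begin{equation}\label{CAM}
\int_{[|z-z_\infty|<s]}|\rho_*-\one_{[y<A_{x_0}]}|\,dz\leq C\e s^{d+1/4}\qquad\text{for $s\leq1/4$}.
\end{equation}
A point of the double cone $[|y-f(x_0)|>|x-x_0|]$ with $s_{j+1}<2|z-z_\infty|\leq s_j$ has distance at least $(\kappa/4-C\e)s_j>\sigma s_j$ from $\p\mathcal H_j$. Thus, within distance $1/4$ from $z_\infty$, we have $\rho_*=0$ in the upper cone and $\rho_*=1$ in the lower cone.

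Since $x_0$ is arbitrary and $\rho_*=\one_{[y<0]}$ for $|y|>\sigma$, it follows that $\rho_*=\one_{[y<f]}$ in $B_{1/4}$ and that $f$ has Lipschitz constant at most $1$. Finally, let $s:=|x_1-x_0|\leq1/32$. Using \eqref{CAM} at both points we get
\[
\int_{[|x-x_0|<s/2]}|A_{x_0}-A_{x_1}|\,dx\leq C\e s^{d+1/4}.
\]
As the functions $A_{x_i}$ are affine, this implies $|\nabla A_{x_0}-\nabla A_{x_1}|\leq C\e s^{1/4}$ and $|f(x_1)-A_{x_0}(x_1)|\leq C\e s^{5/4}$. This is the asserted bound.
\end{proof}

\section{Stability analysis}\label{S5}

We now verify that the solutions in Theorem~\ref{MT1} satisfy the assumptions of Theorem~\ref{T:reg} at large scales.

\begin{lemma}\label{L:apr}
Let $\rho$ solve \eqref{P} on $[0,t_0]$, where $\nu t_0\leq1$ and $\theta(0)=0$ for $|y|>H\geq1$. Then, for $t\leq t_0$ and $l\geq1$,
\begin{gather}
\int_\Omega|y||\theta|\,dz+\int_0^{t_0}\!\!\int_\Omega(|u|^2+S)\leq CH^2,\qquad\int_\Omega(|\theta|+|u|^2)\,dz\leq CH,\label{A1}\\
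\int_{[|y|>l]}(|\theta|+|u|^2)\,dz\leq\frac{CH^2}l,\qquad\nu\int_0^{t_0}\!\!\int_\Omega|\nabla\rho|^2\leq C(H+t_0).\label{A2}
\end{gather}
\end{lemma}
\begin{proof}
The horizontal means of $u_n$ vanish, because $u\in L_2$ is divergence free. We test \eqref{P} with $y\chi(y/N)$, where $\chi$ is a cutoff, and let $N\to\infty$. Using Darcy's law we get
\[
\frac d{dt}\int_\Omega|y||\theta|\,dz=\int_\Omega(\theta_\varphi u_n-\Gamma)\,dz+\nu|\T|=-\int_\Omega\Big(\frac{|u|^2}\Lambda+\Gamma\Big)dz+\nu|\T|.
\]
This gives the first bound in \eqref{A1}. The second follows as in \eqref{TH}. Testing \eqref{ENT} with $\chi(y/N)$ gives the last bound in \eqref{A2}.

Let now $\chi(y)$ increase linearly from $0$ at $l/2$ to $1$ at $l$, and let $\bar p(y)$ be the horizontal mean of $p$. Darcy's law yields
\[
\int_\Omega\chi^2\frac{|u|^2}\Lambda\,dz=\int_\Omega\big((p-\bar p)(\chi^2)'-\chi^2\varphi\big)u_n\,dz,
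\]
and $\|p-\bar p\|_2\leq C\|\nabla_xp\|_2\leq C\|u\|_2$. Hence $\int_{[y>l]}|u|^2\leq C\int_{[y>l/2]}\rho+C\|u\|_2^2/l$. Together with \eqref{A1} and the analogous bound for $y<-l$, this completes the proof.
\end{proof}

Let $\rho_k$ be as in Theorem~\ref{MT1}. By \eqref{P} and Lemma~\ref{L:apr}, a subsequence of $\rho_k(t)$ converges weakly-$*$ to some $\rho(t)$, locally uniformly in $t$. Since $|\theta|={\rm sign}(y)\,\theta$, the integrals of $|\theta_k|$ over bounded sets converge in the same sense. Moreover, $r_k\to0$ in $L_2((0,t_0)\times\Omega)$ for each $t_0<T$.

\begin{lemma}\label{L:strip}
There is $C_0$ such that, if $C_0H\leq t_0<T$, the limit satisfies $\theta(t)=0$ in $[|y|>\sigma t_0/2]$ for all $t\leq t_0$.
\end{lemma}
\begin{proof}
In $[|y|>H]$ we extend $\rho_k$ to negative times by $\one_{[y<0]}$, with $u=r=0$. Since $S\geq0$, the extension is an approximate solution there. Let $L\in[0,\infty]$ be the least number such that $\theta(t)=0$ in $[|y|>L]$ for all $t\leq t_0$.

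We first show that $L<\infty$. After shifting $t_0$ to $0$, we apply Proposition~\ref{P:sed} with $\M=\Omega$, $\eta=1$, and $\phi=\min\{y-l,N-y\}$. By \eqref{A2}, its smallness assumption holds for some $l>H$ and all large $k$. Furthermore $\cU'\subset[y>N/2]$, so that $\limsup_k\omega\leq CH^2t_0/N$. Letting first $k\to\infty$ and then $N\to\infty$, we find that $\rho=0$ for $y>l+3$. The lower half is treated by exchanging the fluids.

Suppose now that $L>\sigma t_0/2$, and put $s:=2L/\sigma>t_0$. We extend the solutions periodically and rescale by $s$ around an arbitrary point $(t,x_0,0)$ with $t\leq t_0$. By \eqref{A1}, the rescaled solutions satisfy
\[
\sup_t\int_{B_1}(|\theta|+|W|^2)\,dz\leq CH/s\leq C/C_0,
\]
and $\omega_{\sigma/2}\to0$ by the definition of $L$. If $C_0$ is large, Corollary~\ref{C:conf} applies with $\sigma/2$ in place of $\sigma$ and with $\eta=\sigma/16\geq H/s$. It shows that $\theta(t)=0$ for $|y|>\sigma s/4=L/2$. This contradicts the minimality of $L$.
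\end{proof}

The last ingredient is a perturbative result for \eqref{MP}. Let $X_0$ and $X_1$ be the spaces of functions with zero mean in ${\rm C}^{1/4}(\T)$ and ${\rm C}^{5/4}(\T)$, respectively. Problem \eqref{MP} can be written as $\p_tf=\cN(f)$, where $\cN(f):=u[\one_{[y<f]}]\cdot(-\nabla f,1)|_{y=f}$.

\begin{prop}\label{P:small}
There is $\e_*>0$ such that each $f_0\in X_1$ with $\|f_0\|_{X_1}\leq\e_*$ is the initial value of a global solution $f$ to \eqref{MP}, which is real-analytic for $t>0$ and satisfies
\[
\|f(t)\|_{X_1}+\|\p_tf(t)\|_{X_0}\leq Ce^{-c_*t}\|f_0\|_{X_1}.
\]
Every continuous distributional solution on $[0,T)$ with this initial value and with $\sup_t\|f(t)\|_{X_1}\leq\e_*$ coincides with $f$.
\end{prop}
\begin{proof}
We flatten the interface by $\Xi(x,y):=(x,y+\chi(y)f(x))$, where $\chi$ is a cutoff equal to $1$ near $0$. The function $\psi:=(p+y\one_{[y<f]})\circ\Xi-\one_{[y<0]}\chi f$ does not jump at $y=0$ and solves
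\[
\dv\big(\Lambda_0A_f(\nabla\psi+\one_{[y<0]}\nabla(\chi f))\big)=0,
\]
where $A_f:=\det(\nabla\Xi)\,\nabla\Xi^{-1}\nabla\Xi^{-\top}$. The matrix $A_f-{\rm id}$ has compact support, vanishes for $f=0$, and is an analytic ${\rm C}^{1/4}$-valued function of $f\in X_1$. By Lemma~\ref{L:A2}~$(iii)$ and a Neumann series, $\nabla\psi$ depends analytically on small $f$ in the piecewise ${\rm C}^{1/4}$-norm. Hence $\cN(f)=-\Lambda_0(A_f\nabla\psi)\cdot n|_{y=0+}$ is analytic from a neighborhood of $0$ in $X_1$ to $X_0$. The linearized potential is \eqref{qs} with $G=f$, so that
\[
\cN(f)=-c_*|\nabla|f+\cN_2(f),\qquad\cN_2(0)=0,\quad\p\cN_2(0)=0.
\]

On the $j$-th Littlewood--Paley block, the $L_\infty$-operator norm of $e^{-c_*t|\nabla|}$ is at most $Ce^{-c2^jt}$. Treating finitely many low modes separately, we see that
\[
\mathcal SF(t):=\int_0^te^{-c_*(t-t')|\nabla|}F(t')\,dt'
\]
satisfies $\sup_te^{\alpha t}\|\mathcal SF\|_{X_1}\leq C_\alpha\sup_te^{\alpha t}\|F\|_{X_0}$ for $0\leq\alpha<c_*$. We apply the contraction principle to
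\[
f=e^{-c_*t|\nabla|}f_0+\mathcal S\cN_2(f),
\]
in the space of continuous functions of $(t,x)$ with $\sup_te^{\alpha t}\|f(t)\|_{X_1}<\infty$. With $\alpha=0$ it gives existence and uniqueness on any time interval, and with $\alpha=3c_*/4$ it gives decay. Then $\cN_2(f)$ decays at the rate $3c_*/2$. This yields the rate $c_*$ for $f$: on the modes of modulus $1$ by direct integration, and on the remaining modes because there the bound for $\mathcal S$ also holds with $\alpha=c_*$.

Finally, $f(\vartheta t,x+t\xi)$ solves $\p_tf=\vartheta\cN(f)+\xi\cdot\nabla f$. For $(\vartheta,\xi)$ near $(1,0)$, the corresponding fixed point problem with $\alpha=0$ is a contraction that depends analytically on $(\vartheta,\xi)$. Evaluating its solution at a point with $t>0$ shows that $f$ is real-analytic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT1}]
Let $C_0H\leq t<T$, where $C_0$ may be enlarged. We rescale $\rho_k$ by $s=t$ around a point $(t,x_0,0)$. By \eqref{A1}, the excess is at most $C(H/t)^2$ for large $k$, and $\omega_{\sigma/2}\to0$ by Lemma~\ref{L:strip}. Theorem~\ref{T:reg} shows that
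\begin{equation}\label{FIN}
\rho(t)=\one_{[y<f(t)]},\qquad\|f(t)-\langle f(t)\rangle\|_{X_1}\leq CH/t.
\end{equation}
The functions $\rho_k(t)$ take values in $[0,1]$ and converge weakly to an indicator function. In view of \eqref{A2}, $\rho_k(t)-\rho(t)\to0$ in $L_1(\Omega)$, and therefore $u[\rho_k(t)]\to u[\rho(t)]$ in $L_2(\Omega)$.

Passing to the limit in \eqref{P}, we obtain $\p_t\rho+\dv(\rho\,u[\rho])=0$ for $t>C_0H$. This means that $\p_tf=\cN(f)$ in the sense of distributions. The mean of $f$ is constant, and $f$ is continuous by \eqref{FIN} and the weak continuity of $\rho$. For large $C_0$, Proposition~\ref{P:small} applies to $f-\langle f\rangle$ with initial time $C_0H$, and it also gives $|\beta\p_tf|\leq1/2$. All assertions now follow for any $T_*=CH$ with $C\geq2C_0$ sufficiently large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MT2}]
We choose the linear mobilities, for which $\Phi=S-\beta\Psi$. For $\rho=\one_{[y<f]}$ and $\nu=0$, the inequality \eqref{ENT} then reads $\dv(\rho(n+\beta u))\leq0$, which is \eqref{RT}. Thus $\rho$ is a solution in the sense of Definition~\ref{D}. After a vertical translation, Theorem~\ref{MT1} applies to the constant sequence $\rho_k=\rho$ with $H=1+\osc f(0)$. The extension satisfies \eqref{RT} for all later times by Proposition~\ref{P:small}.

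In the setting of \cite{MM19} we have $\beta=0$, and the solutions are classical by \cite[Proposition 2.1]{MM19}. If $T_+(f_0)>T_*$, the analytic extension is bounded in $H^s(\T)$ on bounded time intervals, and the continuation criterion \cite[Theorem 1.1 (ii)]{MM19} gives $T_+(f_0)=\infty$. The set of such data is open, because the existence time of a semiflow is lower semicontinuous.
\end{proof}

\appendix
\section{Some technical results}\label{S:A}

\begin{lemma}\label{L:A1}
Let $\nu>0$, and let $\rho_0:\Omega\to[0,1]$ be measurable and equal to $\one_{[y<0]}$ for large $|y|$. Then \eqref{P} has a solution on $[0,\infty)$ with initial value $\rho_0$.
\end{lemma}
\begin{proof}
Given $\alpha>0$, put $\rho^\alpha(t):=\rho_0$ for $t\leq0$. On successive intervals of length $\alpha$, solve the first equation of \eqref{P} with $u$ replaced by the spatial mollification $u^\alpha(t)$, at scale $\alpha$, of $u[\rho^\alpha(t-\alpha)]$. This is a semilinear heat equation with a bounded divergence free drift. Its solution takes values in $[0,1]$, converges rapidly to $\one_{[y<0]}$ as $|y|\to\infty$, and satisfies \eqref{ENT} with equality.

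As in Lemma~\ref{L:apr}, the derivative of $\int|y||\theta^\alpha|\,dz$ is at most $C\|\theta^\alpha\|_2\|u^\alpha\|_2+\nu|\T|$. By Gronwall's lemma, this integral and $\|u^\alpha\|_2$ are bounded on finite time intervals, uniformly in $\alpha$. Then \eqref{ENT} bounds $\nabla\rho^\alpha$ in $L_2$. By the Aubin--Lions lemma and the moment bound, a subsequence of $\theta^\alpha$ converges in $L_1((0,t_0)\times\Omega)$ for all $t_0$, and weakly uniformly in time. Hence $u^\alpha\to u[\rho]$ in $L_2$. We may pass to the limit in the equation and, by lower semicontinuity, in \eqref{ENT}.
\end{proof}

Recall that $\Lambda_0=1/\mu_\pm$ for $\pm y>0$ and that $B=B_{1/2}$. We call $h\in L_2(B)$ \emph{layered harmonic} if $\int_Bh\dv(\Lambda_0\nabla\phi)\,dz=0$ for all compactly supported $\phi\in H^1(B)$ with $\dv(\Lambda_0\nabla\phi)\in L_2(B)$.

\begin{lemma}\label{L:A2}
\begin{itemize}
\item[$(i)$] A layered harmonic function $h$ is smooth up to $[y=0]$ from both sides, and $h$ and $\Lambda_0\p_yh$ do not jump. On compact subsets of $B$, its one-sided derivatives are bounded by multiples of $\|h\|_2$.
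\item[$(ii)$] If $\phi\in H^1_0(B)$ and $-\dv(\Lambda_0\nabla\phi)=\psi\in L_2(B)$, then $\|\Lambda_0\p_y\phi\|_{H^1(B)}$ and the $H^2$-norms of $\phi$ on both halves of $B$ are at most $C\|\psi\|_2$.
\item[$(iii)$] Let $F$ be supported in a fixed compact subset of $\Omega$ and be of class ${\rm C}^{1/4}$ on both sides of $[y=0]$. If $\dv(\Lambda_0\nabla\psi)=\dv F$ and $\nabla\psi\in L_2(\Omega)$, then $\nabla\psi$ has the same piecewise regularity and depends boundedly on $F$.
\end{itemize}
\end{lemma}
\begin{proof}
A function $v$ is determined by the odd function $v(x,y)-v(x,-y)$ and the even function $v(x,|y|)/\mu_++v(x,-|y|)/\mu_-$. In $(i)$ both are harmonic, as one sees by testing with smooth even functions and with smooth odd functions divided by $\Lambda_0$. In $(ii)$ both solve Dirichlet problems for the Laplacian in the convex domain $B$, with right-hand sides in $L_2$. In $(iii)$ they solve a Dirichlet and a conormal problem for the Laplacian in $[y>0]$. The claims follow from the classical interior, $H^2$, and Schauder estimates.
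\end{proof}

\begin{lemma}\label{L:A3}
Let $G\in L_\infty((-1/2,0),L_2(\R^{d-1}))$ satisfy $\p_tG+c_*|\nabla|G=F$ in $(-1/2,0)\times(-1/2,1/2)^{d-1}$, where $F\in L_2({\rm C}^N_{\rm loc})$ for all $N$. Then $G(t)$ is bounded in ${\rm C}^4([-1/4,1/4]^{d-1})$, uniformly for $t\geq-1/4$, in terms of finitely many of these norms.
\end{lemma}
\begin{proof}
Let $\zeta(t,x)$ be a cutoff that equals $1$ near $[-3/8,0]\times[-3/8,3/8]^{d-1}$ and vanishes near the initial and the lateral boundary. Then
\[
(\p_t+c_*|\nabla|)(\zeta G)=\zeta F+G\,\p_t\zeta+c_*[|\nabla|,\zeta]G.
\]
The right-hand side belongs to $L_2(L_2(\R^{d-1}))$. In the interior of $[\zeta=1]$ it belongs to $L_2({\rm C}^N_{\rm loc})$, since there the commutator equals $-|\nabla|((1-\zeta)G)$. The claim follows from Duhamel's formula, because the Poisson kernel has mass one and its derivatives are bounded in $L_2$ outside any neighborhood of $x=0$, uniformly for small times.
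\end{proof}

\begin{thebibliography}{99}

\bibitem{AMW26}
H.~Abels, B.-V. Matioc, and C.~Walker.
\newblock Well-posedness of the gravity-driven Muskat problem in the critical Besov space $B^{1+1/p}_{p,1}(\R)$.
\newblock 2026. arXiv:2612.15014.

\bibitem{AN23}
T.~Alazard and Q.-H. Nguyen.
\newblock Endpoint Sobolev theory for the Muskat equation.
\newblock {\em Comm. Math. Phys.}, 397:1043--1102, 2023.

\bibitem{Al72}
W.~K. Allard.
\newblock On the first variation of a varifold.
\newblock {\em Ann. of Math. (2)}, 95:417--491, 1972.

\bibitem{An90}
S.~B. Angenent.
\newblock Nonlinear analytic semiflows.
\newblock {\em Proc. Roy. Soc. Edinburgh Sect. A}, 115:91--107, 1990.

\bibitem{BL42}
S.~E. Buckley and M.~C. Leverett.
\newblock Mechanism of fluid displacement in sands.
\newblock {\em Trans. AIME}, 146:107--116, 1942.

\bibitem{CV10}
L.~A. Caffarelli and A.~Vasseur.
\newblock Drift diffusion equations with fractional diffusion and the quasi-geostrophic equation.
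\newblock {\em Ann. of Math. (2)}, 171:1903--1930, 2010.

\bibitem{C19}
S.~Cameron.
\newblock Global well-posedness for the two-dimensional Muskat problem with slope less than 1.
\newblock {\em Anal. PDE}, 12:997--1022, 2019.

\bibitem{C20}
S.~Cameron.
\newblock Eventual regularization for the 3D Muskat problem: Lipschitz for finite time implies global existence.
\newblock 2020. arXiv:2007.03099.

\bibitem{CCFG13}
A.~Castro, D.~C\'ordoba, C.~Fefferman, and F.~Gancedo.
\newblock Breakdown of smoothness for the Muskat problem.
\newblock {\em Arch. Ration. Mech. Anal.}, 208:805--909, 2013.

\bibitem{CCFGL12}
A.~Castro, D.~C\'ordoba, C.~Fefferman, F.~Gancedo, and M.~L\'opez-Fern\'andez.
\newblock Rayleigh-Taylor breakdown for the Muskat problem with applications to water waves.
\newblock {\em Ann. of Math. (2)}, 175:909--948, 2012.

\bibitem{CFG23}
A.~Castro, D.~Faraco, and B.~Gebhard.
\newblock Entropy solutions to macroscopic IPM.
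\newblock 2023. arXiv:2309.03637.

\bibitem{CFM22}
A.~Castro, D.~Faraco, and F.~Mengual.
\newblock Localized mixing zone for Muskat bubbles and turned interfaces.
\newblock {\em Ann. PDE}, 8, 2022.

\bibitem{DG57}
E.~De~Giorgi.
\newblock Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli regolari.
\newblock {\em Mem. Accad. Sci. Torino Cl. Sci. Fis. Mat. Nat. (3)}, 3:25--43, 1957.

\bibitem{GGPS19}
F.~Gancedo, E.~Garc\'ia-Ju\'arez, N.~Patel, and R.~M. Strain.
\newblock On the Muskat problem with viscosity jump: global in time results.
\newblock {\em Adv. Math.}, 345:552--597, 2019.

\bibitem{MM19}
A.-V. Matioc and B.-V. Matioc.
\newblock Well-posedness and stability results for a quasilinear periodic Muskat problem.
\newblock {\em J. Differential Equations}, 266:5500--5531, 2019.

\bibitem{MP26}
B.-V. Matioc and G.~Prokert.
\newblock The $N$-dimensional gravity driven Muskat problem.
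\newblock 2026. arXiv:2602.09786.

\bibitem{Me22}
F.~Mengual.
\newblock H-principle for the 2-dimensional incompressible porous media equation with viscosity jump.
\newblock {\em Anal. PDE}, 15:429--476, 2022.

\bibitem{Mur81}
F.~Murat.
\newblock L'injection du c\^one positif de $H^{-1}$ dans $W^{-1,q}$ est compacte pour tout $q<2$.
\newblock {\em J. Math. Pures Appl. (9)}, 60:309--322, 1981.

\bibitem{Mu34}
M.~Muskat.
\newblock Two fluid systems in porous media. The encroachment of water into an oil sand.
\newblock {\em Physics}, 5:250--264, 1934.

\bibitem{N22}
H.~Q. Nguyen.
\newblock Global solutions for the Muskat problem in the scaling invariant Besov space $\dot B^1_{\infty,1}$.
\newblock {\em Adv. Math.}, 394:108122, 2022.

\bibitem{O99}
F.~Otto.
\newblock Evolution of microstructure in unstable porous media flow: a relaxational approach.
\newblock {\em Comm. Pure Appl. Math.}, 52:873--915, 1999.

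\bibitem{Sz12}
L.~Sz\'ekelyhidi, Jr.
\newblock Relaxation of the incompressible porous media equation.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 45:491--509, 2012.

\bibitem{Ta79}
L.~Tartar.
\newblock Compensated compactness and applications to partial differential equations.
\newblock In {\em Nonlinear analysis and mechanics: Heriot-Watt Symposium, Vol. IV}, pages 136--212. Pitman, Boston, 1979.

\end{thebibliography}
\end{document}
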